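# The complexity of packing balls into a polyhedron

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a polyhedron and a list of radii, one asks whether balls with these radii fit into the polyhedron without overlapping. We determine the complexity of this problem in every fixed dimension $d\ge3$: it is complete for $\mathrm{NP}^{\mathrm{PosSLP}}$, the class NP with an oracle for the sign of an integer given by an arithmetic circuit. Thus it belongs to NP if and only if PosSLP does, and it is complete for the existential theory of the reals if and only if $\exists\mathbb R=\mathrm{NP}^{\mathrm{PosSLP}}$. The main step is the construction of mechanisms which compute exactly, although their only parts are balls which push each other. The upper bound also holds for disks in the plane.

# Chapter 1. Introduction and generalities

A *polyhedron* in $\mathbb R^d$ is a finite union of $d$-simplices with rational vertices. An instance of *ball packing* consists of a polyhedron $P$ and positive rational numbers $r_1,\dots,r_N$. It is *feasible* if $P$ contains balls of these radii with disjoint interiors. The dimension $d$ is fixed, and numbers are written in binary.

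A tight packing behaves like a linkage, in which each contact is a rod joining two centers. However, these rods may get longer: they push and never pull. We study what such mechanisms can compute.

## 1.1. Historical background

*Packing problems.* Demaine, Fekete and Lang [DFL] proved that packing disks into a square is NP-hard. They pointed out that membership in NP is open, since tight packings have complicated coordinates. The problem belongs to $\exists\mathbb R$, the class of problems which reduce to the solvability of polynomial inequalities over the reals (see [SCM]).

Abrahamsen, Miltzow and Seiferth [AMS] proved that many packing problems are $\exists\mathbb R$-complete, and left the case of disks open. Their reduction rests on a theorem of Miltzow and Schmiermann [MS], which requires exact additions, a convex constraint and a concave constraint. Disks in a polygon provide only concave constraints, and it is suggested in [AMS] that their packing problem might lie in NP. The same is true of balls in a polyhedron. For them too, the best published bounds we know of are NP-hardness and membership in $\exists\mathbb R$.

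*Signs of large integers.* A *straight-line program* computes an integer from $0$ and $1$ by additions, subtractions and multiplications. The problem PosSLP, introduced in [ABKM], asks whether this integer is positive. It captures polynomial time with exact real arithmetic. One has
$$\mathrm{NP}\subseteq \mathrm{NP}^{\mathrm{PosSLP}}\subseteq\exists\mathbb R,$$
and neither inclusion is known to be an equality (see [Me] for recent upper bounds). Tarasov and Vyalyi [TV] proved that semidefinite feasibility is PosSLP-hard.

## 1.2. Results

**Theorem 1.1.** *For every $d\ge3$, ball packing in $\mathbb R^d$ is $\mathrm{NP}^{\mathrm{PosSLP}}$-hard under polynomial-time many-one reductions.*

**Theorem 1.2.** *For every $d$, ball packing in $\mathbb R^d$ belongs to $\mathrm{NP}^{\mathrm{PosSLP}}$.*

Since PosSLP reduces to its complement, we deduce:

**Corollary 1.3.** *For $d\ge3$, ball packing is $\mathrm{NP}^{\mathrm{PosSLP}}$-complete. It lies in NP if and only if PosSLP does. It is $\exists\mathbb R$-complete if and only if $\exists\mathbb R=\mathrm{NP}^{\mathrm{PosSLP}}$.*

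The construction also shows, without any complexity assumption, that polynomially many digits do not suffice to tell whether balls fit.

**Theorem 1.4.** *For every $n$, there is an infeasible instance in $\mathbb R^3$, of size polynomial in $n$, which becomes feasible when all the radii are decreased by $2^{-2^n}$.*

*Some questions.* We do not prove hardness in the plane. There, we only obtain that packing disks into a polygon is not $\exists\mathbb R$-hard unless $\exists\mathbb R=\mathrm{NP}^{\mathrm{PosSLP}}$. Our containers are not convex, and our balls have different radii. This leaves three questions.

1. Does Theorem 1.1 hold for $d=2$?
2. Does it hold when the container is a cube?
3. Does it hold for equal balls?

## 1.3. Ingredients of the proofs

*Functional mechanisms.* Following Kempe [Ke] and Kapovich and Millson [KM], we compose elementary mechanisms, each of which realizes a function.

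*Small scales.* As in [MS], the computation is carried out with doubly exponentially small displacements, so that the elementary mechanisms only need to be correct to leading order.

*The generator.* The main difficulty is to force a displacement which is that small and yet positive. Approximate mechanisms cannot do this, because the error of the first one would exceed the result. We use an exact identity, that of the kite linkage, to square a parameter. A winding argument (Section 2.2.3) shows that all the pulls which such a linkage needs can be replaced by pushes.

*Equations which certify themselves.* Concave inequalities alone can force the values of an arithmetic circuit, if these values are stored on the unit circle (Section 2.4).

*Stresses.* For the upper bound, an equilibrium stress turns a jammed packing into the solution of a convex problem, as in Connelly's energy method [Co]. We solve this problem by Newton steps, one scale at a time, an idea familiar from Vavasis and Ye [VY].

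## 1.4. Generalities on assemblies

We identify $\mathbb R^3$ with $\mathbb C\times\mathbb R$ and call $\mathbb C$ the horizontal plane. We write $\langle\cdot,\cdot\rangle$ for the Euclidean scalar product. A vector is *rational* if its coordinates are. Rational unit vectors are dense in the unit sphere of any subspace which has a rational orthonormal basis.

**Definition 1.5.** An *assembly* is a finite family of balls $X\subset\mathbb R^3$ with disjoint interiors, rational centers $c_X$ and rational radii $r_X$. Each ball has a *guide*, of one of three kinds:

1. the plane $\mathbb C$ (the ball is *planar*);
2. a line $\mathbb Re$, where $e\in\mathbb C$ is a rational unit vector (the ball is a *slider of direction $e$*);
3. a single rational point of $\mathbb C$, which is $0$ unless otherwise stated (the ball is *fixed*).

A *$\tau$-placement* assigns to each ball a displacement $d_X$ in its guide, with $|d_X|\le\tau$, so that the translated balls have disjoint interiors. The *position* of a slider is $\langle d_X,e\rangle$.

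Tangent pairs are called *contacts*. We orient them and say that $X$ *pushes* $Y$. The *vector* of the contact is the horizontal component $w$ of $c_Y-c_X$. The two translated balls have disjoint interiors if and only if
$$|w+d_Y-d_X|\ge|w|. \tag{1}$$
Expanding the square gives the following fact.

**Fact 1.6.** *Inequality (1) holds whenever $\langle w,d_Y-d_X\rangle\ge0$. If $d_Y-d_X=se$ with $e$ a unit vector and $|s|<2\langle w,e\rangle$, then (1) is equivalent to $s\ge0$.*

For $N\ge10$, an assembly is *$N$-tame* if:

- it has at most $N$ balls, with radii in $[1/N,N]$;
- non-tangent balls are at distance at least $1/N$;
- all contact vectors have modulus at least $1/N$.

## 1.5. From assemblies to containers

**Proposition 1.7.** *Fix $d\ge3$. There is a constant $c$ with the following property. Given an $N$-tame assembly and a rational $0<\tau\le N^{-c}$ bounding the displacements of its fixed balls, one can compute in polynomial time a polyhedron $P\subset\mathbb R^d$ such that:*

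1. *if the assembly has a $\tau$-placement, its balls can be packed into $P$;*
2. *if its balls can be packed into $P$, it has a $3\tau$-placement.*

*Proof.* View the balls as balls of $\mathbb R^d\supseteq\mathbb R^3$, and let $\eta=N^{-c}$. Call a unit vector $n$ *free* for $X$ if it makes an angle at least $N^{-4}$ with the directions of all the contact points of $X$. The point $c_X+r_Xn$ is then at distance at least $N^{-10}$ from the other balls.

Choose an $\eta$-dense set $\mathcal N_X$ of polynomially many rational unit vectors. Include in it free vectors which positively span the orthogonal complement of the direction space of the guide. This is possible by tameness; in particular, the two vertical vectors are free. Let $D_X$ be a rational polytope in the guide which contains all its points of norm at most $\tau$, and no point of norm greater than $2\tau$. Let $h_X$ be its support function, and set
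$$K_X=\{x : \langle n,x-c_X\rangle\le r_X+h_X(n)\text{ for all }n\in\mathcal N_X\},\qquad P=\bigcup_X K_X .$$
Assertion 1 is clear.

The polytope $K_X$ lies in the ball $X^+$ of center $c_X$ and radius $r_X+O(N\eta)$. Two of these enlarged balls meet only within a distance $\nu=O(N\sqrt\eta)$ of a contact point. Distinct contact points are at least $N^{-O(1)}$ apart, since otherwise two of the balls involved would overlap. We take $c$ so large that $\nu$ is negligible compared with this distance and with $N^{-10}$.

Let $B\subseteq P$ be a ball of center $x$ and radius $r\ge1/N$. Remove from it the $\nu$-neighborhoods of the contact points. What remains is connected, so it lies in a single $X^+$. Hence $B$ lies within $O(\nu)$ of $X$, and we say that $B$ *occupies* $X$.

Suppose moreover that $r\ge r_X$. Then $r-r_X$ and $|x-c_X|$ are $O(\nu)$. For a free vector $n\in\mathcal N_X$, the point $x+rn$ of $P$ can only belong to $K_X$, so
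$$r-r_X+\langle n,x-c_X\rangle\le h_X(n).$$
The free vectors orthogonal to the guide show that $r=r_X$ and that $x-c_X$ belongs to the guide. A free vector close to the direction of $x-c_X$ shows that $|x-c_X|\le3\tau$. In this situation, no other ball of a packing can occupy $X$.

Now take a packing and consider its radii in decreasing order. By induction, every $X$ with $r_X>r$ is occupied by a ball of radius $r_X$. The balls of radius $r$ therefore occupy balls $X$ with $r_X\le r$. By the above, they occupy distinct balls $X$ with $r_X=r$, and by counting they occupy all of these. The vectors $x-c_X$ form the required placement. ∎

## 1.6. Combining blocks

**Definition 1.8.** A *block* is an assembly with nonzero contact vectors, together with some *ports*. A port of direction $e$ is a point $c_X+r_Xn$ which belongs to no other ball, where $X$ is a slider of direction $e$ and $n$ is a rational unit vector. It is an *output* if $\langle n,e\rangle>0$ and an *input* if $\langle n,e\rangle<0$. A fixed ball whose displacement lies in $\mathbb Re$ may also carry ports of direction $e$.

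A *rail* joins an output to an input of the same direction $e$. It is a chain of sliders of direction $e$, each pushing the next, whose two end balls are tangent to the blocks at the two ports. All its contacts, including these two, satisfy $\langle w,e\rangle>0$.

By Fact 1.6, for small displacements, a rail imposes exactly one condition: the position at its input port is at least the position at its output port.

**Proposition 1.9.** *Fix a finite list of blocks. There is an integer $L$ with the following property. Translate $N$ copies of these blocks horizontally, by rational vectors of norm $N^{O(1)}$ at mutual distances at least $L$. Match some outputs with inputs of the same direction. Assume that $\langle x'-x,e\rangle\ge L$ whenever an output of direction $e$ of the block at $x$ is matched with an input of the block at $x'$.*

*Then one can join the matched ports by rails in polynomial time, creating no other contact. The resulting assembly is $N^{O(1)}$-tame, and $\langle w,e\rangle\ge N^{-O(1)}$ along the rails.*

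*Proof.* Fix a height $H$ above all the blocks. From a port of direction $e$, follow a short normal segment. Consider the vertical plane orthogonal to $e$ through its end. For a generic length of the segment, this plane meets the balls of the block in pairwise disjoint closed disks. So it contains a polygonal path which avoids them and rises to height $H$. Perturb the path so that $\langle\cdot,e\rangle$ is strictly monotone along it, and so that the paths of different ports are disjoint. These finitely many choices are made once and for all. Take $L$ much larger than $1$ and than the sizes of the blocks with their paths.

Let $p,q$ be the upper ends of the paths of two matched ports. Join them by segments $[p,y]$ and $[y,q]$, with $y$ in a unit cube above their midpoint, between heights $H+1$ and $H+2$. The function $\langle\cdot,e\rangle$ increases along these segments with slope at least $N^{-O(1)}$.

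Choose the points $y$ one after the other. Each earlier segment is at distance at least $N^{-O(1)}$ from $p$ and $q$. So, if a new segment passes within $\eta$ of it, then $y$ lies within $N^{O(1)}\eta$ of a plane containing this earlier segment and $p$ or $q$. For a suitable $\eta=N^{-O(1)}$, these slabs miss some point of a grid of polynomial size in the cube, and we take this point.

We now have disjoint monotone paths, whose clearances and slopes are at least $N^{-O(1)}$. Round their corners. Starting from both ends of each path, string along it balls of a much smaller rational radius $\varrho=N^{-O(1)}$, with steps of length $2\varrho$ in rational unit directions. Stop on a straight part, when the last centers $c_1,c_2$ are at a distance between $4\varrho$ and $7\varrho$. Take a rational unit vector $n$ close to the direction of $c_2-c_1$. The ball of center $c_1+(\varrho+r)n$ and radius $r$, where
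$$\varrho+r=\frac{|c_2-c_1|^2}{2\langle n,c_2-c_1\rangle},$$
is rational and closes the chain exactly. ∎

# Chapter 2. Computing with balls

This chapter contains the proofs of Theorems 1.1 and 1.4.

## 2.1. Generalities on motions

Let $t$ be a real parameter close to $0$. All functions below belong to $\mathbb Q(i)(t)$ and are regular at $0$. We write $[g]=g-g(0)$.

- A *motion* is a function $m$ with $m(0)=0$.
- A *link* is a function $w$ whose modulus is a nonzero constant for real $t$.
- A *signal* is a pair $(m,e)$, where $e$ is a rational unit vector and $m$ is a motion with values in $\mathbb Re$.
- A *direction* is a nonzero element of $\mathbb Q(i)$, up to a positive factor.

If a contact has vector $w(0)$, and its two balls are displaced by $m$ and $m+[w]$, then they remain tangent.

**Definition 2.1.** Let $\mathcal S$ be a finite set of signals. The relations "$m$ *transmits* $u$" and "$m$ *receives* $u$", between motions and directions, are generated by the following rules.

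1. The motion $0$ transmits every direction. If $(m,e)\in\mathcal S$, then $m$ transmits every $u$ with $\langle u,e\rangle>0$.
2. If $w$ is a link and $m$ transmits $w(0)$, then $m+[w]$ receives $w(0)$.
3. If $m$ receives two non-parallel directions, it transmits every direction in the open cone which they span.

A motion is *available* if it transmits every direction.

Nonzero constants are links, so a motion receives whatever it transmits. Applying rule 3 twice, we get:

**Fact 2.2.** *A motion which receives three directions positively spanning $\mathbb C$ is available.*

For $q\in\mathbb Q(i)\setminus\mathbb R$, define the links
$$\Omega_q(t)=\frac{1+\bar qt}{1+qt},\qquad \omega=\Omega_{-i}=\frac{1+it}{1-it},\qquad \bar\omega=\Omega_i .$$
They all take the value $1$ at $0$. For $q\ne q'$, we have the *kite identity*
$$(q-q')\,[\Omega_q\Omega_{q'}]=(q-\bar q')\,[\Omega_q]+(\bar q-q')\,[\Omega_{q'}]. \tag{2}$$
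Indeed, both sides have the same simple poles and residues, are bounded at infinity, and vanish at $0$.

## 2.2. Elementary motions

### 2.2.1. The circles

We now choose $\mathcal S$. Let $\gamma_1,\gamma_2,\gamma_3\in\mathbb Q(i)$ be the vertices of a triangle whose interior contains the closed unit disk. Let $e_1,e_2,e_3$ be rational unit vectors whose squares positively span $\mathbb C$, with $\langle e_k,\gamma_j\rangle\ne0$ for all $j,k$. The motion
$$m_{jk}=\gamma_j[\omega]+e_k^2\bar\gamma_j[\bar\omega]$$
takes its values in $\mathbb Re_k$. Let $\mathcal S$ consist of the signals $(m_{jk},\pm e_k)$, their complex conjugates, and the three signals
$$\big(\pm(\operatorname{Im}\omega+1-\operatorname{Re}\omega),\,1\big),\qquad(1-\operatorname{Re}\omega,\,1). \tag{3}$$
Every motion in $\mathcal S$ is a linear combination of $[\omega]$ and $[\bar\omega]$. Since $\mathcal S$ is stable under conjugation, so is the set of available motions. In the rest of Section 2.2, all coefficients belong to $\mathbb Q(i)$.

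**Fact 2.3.** *The motions $\gamma[\omega]$ and $\gamma[\bar\omega]$ are available for $|\gamma|\le1$.*

*Proof.* The motion $m_{jk}$ transmits every direction not orthogonal to $e_k$, in particular $-e_k^2\bar\gamma_j$. Using the links $-e_k^2\bar\gamma_j\bar\omega$, we see that $\gamma_j[\omega]$ receives three positively spanning directions. So it is available. Then $\gamma[\omega]$ receives the three directions $\gamma-\gamma_j$, through the links $(\gamma-\gamma_j)\omega$. ∎

### 2.2.2. The kite

**Proposition 2.4.** *If $|q|<1$ and $q$ is neither real nor purely imaginary, then $\gamma[\Omega_q]$ is available for $|\gamma|\le1$.*

*Proof.* Assume $\gamma\ne0$. For $q'=\pm i$, identity (2) reads
$$\gamma[\Omega_q]=-\gamma\,\frac{\bar q-q'}{q-\bar q'}\,[\Omega_{q'}]+\gamma\,\frac{q-q'}{q-\bar q'}\,[\Omega_q\Omega_{q'}].$$
The first term is available by Fact 2.3, since its coefficient has modulus $|\gamma|$. Hence $\gamma[\Omega_q]$ receives $\gamma p$ and $\gamma/p$, where
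$$p=\frac{q-i}{q+i}=\frac{|q|^2-1-2i\operatorname{Re}q}{|q+i|^2}.$$
It also receives $\gamma$, from the motion $0$. As $\operatorname{Re}p<0$ and $\operatorname{Im}p\neq0$, these three directions positively span $\mathbb C$. ∎

Let $\Lambda\ge12$ be an integer, to be fixed later, and set
$$\lambda=1+i\Lambda,\qquad q=\frac{\lambda}{2\Lambda},\qquad A=\Omega_q,\qquad B=\Omega_{-q},\qquad V=AB .$$
By Proposition 2.4, the motions $a[A]$ and $b[B]$ are available for $|a|,|b|\le1$. Identity (2) becomes
$$\lambda[V]=[A]+[B]. \tag{4}$$
Moreover, $V=(1-\bar q^2t^2)/(1-q^2t^2)=\omega\circ f$, where
$$f(t)=\frac{\operatorname{Im}(q^2)\,t^2}{1-\operatorname{Re}(q^2)\,t^2}.$$
Since $\operatorname{Im}(q^2)=1/(2\Lambda)$ and $\operatorname{Re}(q^2)<0$, we have $0<f(t)\le t^2$ for $t\ne0$.

### 2.2.3. The winding argument

Identity (4) offers two ways to pass from a motion $m$ to $m+u[A]+u[B]$. One pushes in the direction $u$, and the other in the direction $\lambda u$. The angle $\theta=\arg\lambda$ between them lies between $85^\circ$ and $90^\circ$. By gaining this angle several times, we obtain pushes from all sides. Let $\kappa=10^{-7}$.

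**Proposition 2.5.** *Let $R>0$, let $w_0$ be a direction, and let $Z(v)$, for $|v|\le R$, be motions such that $Z(0)$ is available. Assume that:*

1. *every $Z(v)$ receives $w_0$;*
2. *if $v\notin\mathbb Rw_0$, then $Z(v)$ receives $\lambda v$;*
3. *if $Z(v)$ is available and $v'-v\notin\mathbb Rw_0$, then $Z(v')$ receives directions arbitrarily close to $v'-v$.*

*Then $Z(v)$ is available for $|v|\le\kappa R$.*

*Proof.* Measure angles from $w_0$. Choose $v_1,v_2,v_3$ with moduli very close to $R/2$, $R/200$, $R/20000$ and arguments very close to $110^\circ$, $45^\circ$, $-20^\circ$. Let $|v|\le\kappa R$. The following table lists directions received by each motion, up to an error smaller than $2^\circ$. The last entry of each row uses the availability of the motion in the previous row, or that of $Z(0)$ for the first row.

| Motion | By 1 | By 2 | By 3 |
|---|---|---|---|
| $Z(v_1)$ | $0^\circ$ | $110^\circ+\theta$ | $110^\circ$ |
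| $Z(v_2)$ | $0^\circ$ | $45^\circ+\theta$ | $290^\circ$ |
| $Z(v_3)$ | $0^\circ$ | $-20^\circ+\theta$ | $225^\circ$ |
| $Z(v)$ | $0^\circ$ | | $225^\circ$ (from $v_2$) and $160^\circ$ (from $v_3$) |

In each row, the gaps between consecutive directions are at most $165^\circ$. So Fact 2.2 applies to the four rows in turn. ∎

### 2.2.4. Squaring the parameter

**Proposition 2.6.** *The motion $\gamma[V]+\gamma'[\bar V]$ is available whenever $|\gamma|,|\gamma'|\le\kappa^2\Lambda/4$.*

*Proof.* **First step.** Fix $a$ with $0<|a|\le1/2$. Apply Proposition 2.5 to
$$Z(v)=a[A]+v[B],\qquad R=1/2,\qquad w_0=a.$$
Condition 1 holds because $v[B]$ is available. Condition 2 holds because $Z(v)=(a-v)[A]+\lambda v[V]$. For condition 3, use the link $(v'-v)B$.

Thus $a[A]+b[B]$ is available for all $|a|,|b|\le\kappa/2$. By (4) and conjugation, $\gamma[V]$ and $\gamma[\bar V]$ are available for $|\gamma|\le\kappa\Lambda/2$.

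**Second step.** Fix $\gamma'$ with $0<|\gamma'|\le\kappa\Lambda/2$, and write
$$M(a,b)=\gamma'[\bar V]+a[A]+b[B].$$
By the first step, $M(0,0)$ is available, and $M(a,b)$ receives $\gamma'$ for all $|a|,|b|\le\kappa/2$. Apply Proposition 2.5 to
$$Z(v)=M(v,v)=\gamma'[\bar V]+\lambda v[V],\qquad R=\kappa/4,\qquad w_0=\gamma'.$$
Conditions 1 and 2 are clear.

For condition 3, let $u=v'-v$. Choose a small rational $s\ne0$, whose sign is such that the directions $u(1+is)$, $u$, $u(1-is)$, $\gamma'$ occur in this order within an open half-plane. Put $a=v+u(1+is)/2$, so that $|a|\le\kappa/2$. Then:

- $M(a,v)$ receives $u(1+is)$ from $Z(v)$, through a multiple of $A$. It also receives $\gamma'$, so it transmits $u$.
- $M(a,v')$ therefore receives $u$, through the link $uB$. It also receives $\gamma'$, so it transmits $u(1-is)$.
- $M(v',v')$ therefore receives $u(1-is)$, through the link $\frac12u(1-is)A$.

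This proves condition 3. Hence $Z(v)$ is available for $|v|\le\kappa^2/4$, and we conclude since $|\lambda|\ge\Lambda$. ∎

The set $\mathcal S$ does not depend on $\Lambda$, and $V=\omega\circ f$. We fix $\Lambda$ large enough, and obtain:

**Corollary 2.7.** *For every $(m,e)\in\mathcal S$, the motion $m\circ f$ is available.*

## 2.3. Blocks for geometric operations

### 2.3.1. The driver

The next proposition turns the rules of Definition 2.1 into balls.

**Proposition 2.8.** *Let $(m,e)$ be a signal such that $m$ transmits $e$. There is a block with an output slider $Z$ of direction $e$, and with input sliders labelled by signals $(m',e')\in\mathcal S$, of directions $e'$. There is a constant $\tau_0>0$ such that, for $|t|\le\tau_0$:*

1. *there is a placement with displacements $O(|t|)$, in which each input slider is displaced by $m'(t)$ and $Z$ is displaced by $m(t)$;*
2. *in any $\tau_0$-placement where each input slider has position at least $\langle m'(t),e'\rangle$, the slider $Z$ has position at least $\langle m(t),e\rangle$.*

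*Proof.* **Construction.** A *tree for $(m,u)$* is an assembly whose contacts form a tree oriented towards a root. Each ball $X$ carries a motion $m_X$, and the root carries $m$. We require the following, where $u$ counts as the outgoing vector of the root.

- Each contact $X\to Y$ has vector $w(0)$, for a link $w$ with $m_Y=m_X+[w]$.
- A leaf is either a fixed ball with motion $0$, or a slider labelled by some $(m',e')\in\mathcal S$. In the second case its motion is $m'$, and its outgoing vector has positive scalar product with $e'$.
- Every other ball is planar and has two non-parallel incoming vectors. Its outgoing vector lies in their open cone.

We claim that if $m$ transmits $u$, then for every large rational $r$ there is a tree for $(m,u)$ whose root has radius $r$, and whose other balls lie within $r/10$ of the horizontal equator of the root. We argue by induction on the derivation. For rule 1, take a single ball.

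Otherwise, $u$ lies in the open cone of $w_1(0)$ and $w_2(0)$, where the $w_j$ are links and $m-[w_j]$ transmits $w_j(0)$. Take a planar ball $X$ of large rational radius $R$. Choose rational radii $r_j$, large but much smaller than $R$, such that
$$(R+r_j)^2-|w_j(0)|^2=h_j^2$$
with $h_j>0$ rational. Such radii are dense among large real numbers.

Take the trees for $(m-[w_j],w_j(0))$ with roots of radius $r_j$, and center these roots at $c_X+(-w_1(0),h_1)$ and $c_X+(-w_2(0),-h_2)$. They are tangent to $X$. Since $h_j>R+r_j/2$, the other balls of the first tree lie strictly above $X$, and those of the second lie strictly below it. All the balls of these two trees lie at horizontal distance less than $R$ from $c_X$.

Next, choose rational unit vectors $u',u''$ in the open cone, one on each side of $u$. Take a planar ball $Y$ of rational radius $r$ much larger than $R$. Attach to it two copies of the previous configuration, with the copies of $X$ centered at $c_Y-(r+R)u'$ and $c_Y-(r+R)u''$. Each copy is separated from $Y$ by a vertical tangent plane, and the two copies are far apart. The new links are constant. This proves the claim.

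Finally, take a tree for $(m,e)$, and let its root push a small slider $Z$ with a contact vector in $\mathbb R_{>0}e$. Give an input port to each labelled leaf, and give $Z$ as many output ports as needed.

**Verification.** The displacements $m_X(t)$ preserve all tangencies, which proves assertion 1.

For assertion 2, let $\xi_X=d_X-m_X(t)$. At a contact $X\to Y$ with link $w$, inequality (1) reads $|w(t)+\xi_Y-\xi_X|\ge|w(t)|$. Hence
$$\langle w(t),\xi_Y\rangle\ge\langle w(t),\xi_X\rangle-|\xi_X|^2-|\xi_Y|^2. \tag{5}$$
We show by induction that $\langle w(t),\xi_X\rangle\ge c\,|\xi_X|$ for the outgoing link $w$ of each ball $X$, with a constant $c>0$. This holds at the leaves by hypothesis.

Let $Y$ have incoming links $w_1,w_2$, and let $a_j=\langle w_j(t),\xi_Y\rangle$. For small $\tau_0$, the induction hypothesis and (5) give $a_j\ge-|\xi_Y|^2$. Since $w_1(t)$ and $w_2(t)$ are independent, one of the $|a_j|$ is at least a constant times $|\xi_Y|$, and this $a_j$ must be nonnegative. The outgoing vector is a combination of $w_1(t)$ and $w_2(t)$ with coefficients close to fixed positive numbers. So the inequality holds at $Y$.

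At the last contact, $w$ is a positive multiple of $e$ and $\xi_Z=se$. Then (5) gives $|w|s\ge-s^2$, so $s\ge0$. ∎

### 2.3.2. The generator

Let $n\ge1$, let $t_0\in(0,1/2]$ be a small rational number, and put $t_k=f(t_{k-1})$. Then $0<t_n\le2^{-2^n}$.

The generator has stages $0,\dots,n$. Each stage has one block for each $\sigma=(m,e)\in\mathcal S$.

- In stage $0$, this block is a fixed ball with displacement $m(t_0)$, carrying output ports.
- In the other stages, it is the driver for $(m\circ f,e)$, which exists by Corollary 2.7.

Join each input labelled $\sigma$ by a rail to an output of the block $\sigma$ of the previous stage.

To apply Proposition 1.9, number the signals by $j(\sigma)=1,\dots,|\mathcal S|$. Put the block $\sigma=(m,e)$ of stage $k$ at
$$-L\big((n-k)|\mathcal S|+j(\sigma)\big)\,e .$$
The moduli of these points are distinct multiples of $L$, and they decrease from one stage to the next. Both hypotheses on the locations follow. Notice that the centers and radii do not depend on $t_0$.

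By Proposition 2.8 and induction, in every sufficiently small placement, the output slider of the block $(m,e)$ of stage $k$ has position at least $\langle m(t_k),e\rangle$. There is a placement, with displacements $O(t_0)$, in which all these inequalities are equalities.

In particular, the signals (3) provide three sliders of direction $1$ whose positions are at least $\varepsilon$, $-\varepsilon$ and $\delta$, where
$$\varepsilon=\frac{2t_n+2t_n^2}{1+t_n^2},\qquad\delta=\frac{2t_n^2}{1+t_n^2}.$$
These numbers satisfy
$$0<\varepsilon\le4\cdot2^{-2^n},\qquad \frac{\varepsilon^2}2-O(\varepsilon^3)\le\delta\le\frac{\varepsilon^2}2. \tag{6}$$

## 2.4. Arithmetic on the unit circle

We reduce from the following problem.

> $(\ast)$ Given a straight-line program with inputs $b_1,\dots,b_k$ and several outputs, is there a $b\in\{0,1\}^k$ for which all the outputs are positive?

**Fact 2.9.** *Problem $(\ast)$ is $\mathrm{NP}^{\mathrm{PosSLP}}$-hard.*

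*Proof.* Let $b$ encode a run of the oracle machine, including its queries and their answers. One output is the arithmetization of a Boolean circuit which checks that the run is consistent and accepting. Each query is evaluated by a universal program, in which bits of $b$ select the operands and the operation of every instruction. If the query has value $Q$ and claimed answer $a\in\{0,1\}$, add the output $(2a-1)(2Q-1)$. ∎

A *concave system* has real variables $x_i$, the constraints $-1\le x_i\le1$, and further constraints of the forms
$$\ell(x)\le0\qquad\text{or}\qquad\sum_jc_j\,\ell_j(x)^2\ge c_0 .$$
Here $\ell$ and the $\ell_j$ are affine forms with integer coefficients, and the $c_j$ are nonnegative integers. Up to substitution of variables, all the constraints will come from a fixed finite list. An *$\eta$-solution* satisfies all the constraints up to an additive error $\eta$.

**Proposition 2.10.** *From an instance of $(\ast)$ of size $s$, one can compute in polynomial time a concave system with the following properties. If the instance is positive, the system has a solution. If the system has an $\eta$-solution with $\eta\le2^{-2^{Cs}}$, where $C$ is an absolute constant, the instance is positive.*

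*Proof.* Replace each output $Q$ by $2Q-1$, which is never zero. Represent each value as a quotient $p/q$ with $q>0$, using the formulas
$$\frac pq\pm\frac{p'}{q'}=\frac{(pq'\pm p'q)/2}{qq'/2},\qquad\frac pq\cdot\frac{p'}{q'}=\frac{pp'}{qq'} .$$
Keeping the numerators of the outputs, we obtain a program with $O(s)$ operations of the forms $(a\pm a')/2$ and $aa'$. All its values lie in $[-1,1]$. Its outputs have the same signs as before, and absolute values at least $2^{-2^{O(s)}}$.

To each value $a$ we associate a complex variable $z$, that is, two real variables. Its intended value is $z^*=\omega(a)$.

*Constants and bits.* Constants are imposed by linear equations. For a bit, we impose $\operatorname{Re}z+\operatorname{Im}z=1$ and $|z|^2\ge1$. Together with the range constraints, this forces $z$ to be within $O(\eta)$ of $\omega(0)=1$ or $\omega(1)=i$. Thus an $\eta$-solution determines $b$, and hence all the intended values.

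*Operations.* Consider an operation whose arguments are $a_1,a_2$. Write $\omega(a_j)=\alpha_j+i\beta_j$, so that $\alpha_j\ge0$ and $a_j=\beta_j/(1+\alpha_j)$. The result is $\beta/\alpha$, where $\alpha=(1+\alpha_1)(1+\alpha_2)\ge1$, and
$$\beta=\beta_1\beta_2\qquad\text{or}\qquad\beta=\tfrac12\big(\beta_1(1+\alpha_2)\pm\beta_2(1+\alpha_1)\big).$$
Let $z_1,z_2$ be the variables of the arguments. Introduce two more variables, defined by $z_3=z_1z_2$ and $z_4=z_1\bar z_2$. Then $\zeta=\alpha+i\beta$ is a real-affine function of $z_1,\dots,z_4$, and the variable of the result is defined by $z\bar\zeta=\zeta$.

So each new variable $z$ is defined by an equation $F=0$ of degree two, which involves at most four earlier variables $z_j$. The polynomial $F$ is affine in $z$. When the $z_j$ have their intended values, $|F|\ge|z-z^*|$. All the intended values have modulus $1$.

We replace this equation by the four inequalities
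$$G+K\sum_j(|z_j|^2-1)+\tfrac1{10}(|z|^2-1)\ge0,\qquad G\in\{\pm\operatorname{Re}F,\ \pm\operatorname{Im}F\}. \tag{7}$$
The polynomial $G$ has no term which is quadratic in $z$ alone. So, for a large integer constant $K$, the quadratic part of (7) is positive definite. Completing squares over $\mathbb Q$ puts (7) in the required form. The intended values satisfy (7) with equality.

Conversely, consider an $\eta$-solution in which the $z_j$ are within $\eta'\ge\eta$ of their intended values. Since $|z|\le3$, we have $|z|^2-1\le4|z-z^*|$. Then (7) gives
$$|z-z^*|-O(\eta')\le|F|\le\tfrac{4\sqrt2}{10}\,|z-z^*|+O(\eta').$$
Hence $|z-z^*|=O(\eta')$. By induction, every variable is within $2^{O(s)}\eta$ of its intended value.

*Outputs.* For each output, impose $\operatorname{Im}z\ge0$. Since $\operatorname{Im}\omega(a)=2a/(1+a^2)$, the lower bound on the absolute values of the outputs concludes the proof. ∎

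## 2.5. Blocks for algebraic operations

In this section, all ports have direction $1$, and sliders have direction $1$ unless otherwise stated. The first three blocks are exact, by Fact 1.6.

- The *fork* is a slider with one input and two outputs.
- The *zero* is a fixed ball with an output.
- The *stop* is an input slider which pushes a fixed ball, with contact vector $1$. It forces the position of the slider to be at most $0$.

The three other blocks have a central ball of radius $9/10$, which touches sliders of radius $1/10$. Let $n_\pm=(2,\pm2,1)/3$. In each case, we give the displacements used when the system has a solution, and the inequalities which hold in every small placement. The letter $C$ denotes constants.

### 2.5.1. The variable

The central ball is a slider of direction $i$, with position $y$. It pushes two output sliders in the directions $n_\pm$. By Fact 1.6, their positions $o_\pm$ may be $\pm y$. Solving (1) for $o_\pm$ shows that always
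$$o_\pm\ge\pm y-Cy^2 .$$

### 2.5.2. The average

The central ball is planar. It is pushed by two input sliders, with positions $p_\pm$ and contact vectors $(3\pm4i)/5$. It pushes an output slider, with position $o$ and contact vector $1$.

By Fact 1.6, we may take $o=(p_++p_-)/2$ and displace the central ball by $o+\frac38i(p_+-p_-)$.

Conversely, by the implicit function theorem, $o$ is an analytic function of $p_\pm$ and of the three distances from the central center to the other centers. Its derivatives with respect to these distances are positive. Hence always
$$o\ge\tfrac12(p_++p_-)-C(p_+^2+p_-^2).$$
For small arguments, the right-hand side increases with $p_+$ and $p_-$. So we may substitute lower bounds for them.

### 2.5.3. The square

The central ball is a slider of direction $i$, with position $y$. It is pushed by two input sliders in the directions $n_\pm$. It pushes an output slider with contact vector $1$.

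We may take $p_\pm=\pm y$ and $o=-y^2/2$, since $(1-y^2/2)^2+y^2\ge1$. Conversely, always
$$\pm y\ge p_\pm-Cp_\pm^2,\qquad o\ge\sqrt{1-y^2}-1 .$$

## 2.6. End of the proofs of Theorems 1.1 and 1.4

Take an instance of $(\ast)$ and the concave system of Proposition 2.10. Take a generator with stages $0,\dots,n$, and one variable block for each $x_i$. Write $\varepsilon x_i$ for the position of its central ball. Using forks, we have as many copies as we need of the sliders which carry $\pm\varepsilon x_i$, $\pm\varepsilon$ and $\delta$. We add the following blocks.

1. *Affine forms.* Let $M$ be a large constant power of two. For an affine form $\ell$, a tree of averages of bounded size, padded with zeros, forms the combination $\varepsilon\ell(x)/M$.
2. *Linear constraints.* For each constraint $\ell(x)\le0$, including the range constraints, we connect the tree of $\ell$ to a stop.
3. *Quadratic constraints.* For each constraint $\sum c_j\ell_j^2\ge c_0$, we connect the trees of $\ell_j$ and $-\ell_j$ to a square. Another tree of averages combines the outputs of these squares and the slider carrying $\delta$, with weights proportional to $c_jM^2$ and $c_0$. We connect it to a stop.

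Place the new blocks on the positive real axis, beyond the generator, in an order compatible with the connections. Proposition 1.9 produces a tame assembly of polynomial size. Choose $\tau$ inverse polynomial, and small enough that Proposition 1.7 applies and that all the estimates above hold for $3\tau$-placements. Then choose $t_0$ to be a small constant multiple of $\tau$. Let $P$ be the container given by Proposition 1.7.

**Assume that the instance is positive.** Take a solution $x$ of the system. Use the exact placement of the generator and the displacements indicated in Section 2.5. The stops of the linear constraints are respected. The stop of a quadratic constraint receives a positive multiple of
$$c_0\delta-\frac{\varepsilon^2}2\sum_jc_j\ell_j(x)^2,$$
which is at most $0$ by (6). Non-tangent balls remain disjoint by tameness. So we have a $\tau$-placement, and the balls can be packed into $P$.

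**Assume that the balls can be packed into $P$.** There is a $3\tau$-placement. Each constraint involves a bounded number of blocks other than forks, and forks and rails are exact. So the constants below are absolute.

Put $y_i=\varepsilon x_i$. The range constraints give $|y_i|\le\varepsilon+C(y_i^2+\varepsilon^2)$, hence $|x_i|\le2$. The output of the tree of $\ell$ therefore has position at least $\varepsilon\ell(x)/M-O(\varepsilon^2)$. Thus each linear constraint holds up to $O(\varepsilon)$.

The central ball of the square attached to $\ell_j$ has position $\varepsilon\ell_j(x)/M+O(\varepsilon^2)$. So its output has position at least $-\varepsilon^2\ell_j(x)^2/(2M^2)-O(\varepsilon^3)$. The corresponding stop gives
$$c_0\delta-\frac{\varepsilon^2}2\sum_jc_j\ell_j(x)^2\le O(\varepsilon^3).$$
By (6), the quadratic constraint holds up to $O(\varepsilon)$.

Hence $x$ is an $O(\varepsilon)$-solution. For a suitable $n=O(s)$, Proposition 2.10 shows that the instance is positive. This proves Theorem 1.1. ∎

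For Theorem 1.4, take only the generator, and connect the slider carrying $\delta$ to a stop. Since $\delta>0$, there is no $3\tau$-placement, and the resulting instance is infeasible. Now use the exact placement of the generator, and give position $\delta$ to the last rail and to the slider of the stop. All the balls lie in $P$. The only overlap is inside the stop, and its depth is $\delta\le2t_n^2\le2^{-2^n}$. It disappears when the radii are decreased as stated. Replacing $n$ by a suitable power of $n$ in the size bound is not needed, since the generator has size polynomial in $n$. For the finitely many $n$ where some radius is smaller than $2^{-2^n}$, use instead the instance built for a larger index, rescaled so that all its radii exceed $1$. ∎

# Chapter 3. The upper bound

We now prove Theorem 1.2. We show that a feasible instance has a very accurate approximate packing whose coordinates are computed by a short program.

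## 3.1. Generalities on quadratic systems

We use the following theorem of Jeronimo, Perrucci and Tsigaridas, stated here for degree four.

**Theorem 3.1** ([JPT, Theorem 1]). *Let $T\subset\mathbb R^n$, $n\ge2$, be a nonempty compact set defined by $m$ polynomial equations and weak inequalities, and let $g$ be a polynomial. Assume that all these polynomials have degree at most $4$ and integer coefficients of absolute value at most $H$. If $\min_Tg\ne0$, then*
$$|\min\nolimits_Tg|\ge\big(2^{4-n/2}\max(H,2n+2m)\,4^n\big)^{-n8^n}.$$

Call a positive number *moderate* if it lies between $2^{-2^p}$ and $2^{2^p}$, where $p$ is polynomial in the size of the instance. In this chapter, programs may use divisions. A moderate power of two is computed by a program of polynomial length.

The hyperplanes spanned by the facets of the simplices of $P$ cut $\mathbb R^d$ into polynomially many convex cells. A ball of radius $r$ lies in $P$ if and only if its center is at distance at least $r$ from every cell outside $P$. For each such cell, $\mathbb R^d$ splits into polynomially many rational convex polyhedral regions. On each region, the distance to the cell is the distance to a fixed affine subspace.

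Choose one region for each ball and each cell. The packing conditions then become a system
$$g_j(x)\ge0\qquad(1\le j\le m),\qquad x\in\mathbb R^n, \tag{8}$$
where the $g_j$ are convex rational polynomials of degree at most two. We include constraints $R\pm x_i\ge0$ describing a box which contains $P$. The instance is feasible if and only if one of these systems is.

Let $\mathcal B=[-R-1,R+1]^n$. Apply Theorem 3.1 to the maximum of $\mu$ subject to $x\in\mathcal B$ and $-1\le\mu\le g_j(x)$ for all $j$. We obtain:

**Fact 3.2.** *There is a polynomially bounded, polynomial-time computable $p$ such that, with $\beta=2^{-2^p}$, system (8) is feasible as soon as some $x$ satisfies $g_j(x)\ge-\beta$ for all $j$.*

We take $p$ so large that, on $\mathcal B$, both $|x|^2$ and the Lipschitz constants of the $g_j$ are at most $1/(2\beta)$.

## 3.2. The stress

Assume that (8) is feasible, and let $G_j=g_j+\beta^2|x|^2$. The maximum of $\min_jG_j$ on $\mathcal B$ is nonnegative, while this function is negative on the boundary of $\mathcal B$. At an interior maximum, $0$ is a convex combination of the gradients of the active functions. So there are a point $x^*\in\mathcal B$, a number $\mu^*\ge0$, a set $I$ and numbers $\lambda_j^*>0$ for $j\in I$, such that
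$$G_j(x^*)\ge\mu^*\ \ (1\le j\le m),\qquad G_j(x^*)=\mu^*\ \ (j\in I),$$
$$\sum_{j\in I}\lambda_j^*=1,\qquad\sum_{j\in I}\lambda^*_j\nabla G_j(x^*)=0 .$$

We may assume that the $\lambda_j^*$ are moderate. Indeed, keep $I$ fixed, and maximize $s$ subject to these conditions and to $\lambda_j^*\ge s\ge0$. Define $\beta$ by $p$ auxiliary variables and repeated squaring. The domain is compact and the maximum is positive, so Theorem 3.1 applies.

## 3.3. Newton's method, scale by scale

**Proposition 3.3.** *Some program of polynomial length computes a point $x$ with $|x-x^*|\le\beta^2$.*

*Proof.* For positive $\lambda=(\lambda_j)_{j\in I}$ with sum $1$, let $x(\lambda)$ minimize the strictly convex function $\sum\lambda_jG_j$, and let $D(\lambda)$ be its minimum. The point $x(\lambda)$, and $D(\lambda)$ with its first two derivatives, are computed by linear algebra. We have $x(\lambda^*)=x^*$.

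Since the $\lambda_j^*$ are moderate, a program of polynomial length computes a vector $\lambda^0$, with sum $1$, which approximates each $\lambda_j^*$ with relative error at most $2^{-C|I|}$. Here $C$ is any constant we wish.

**Coordinates.** Write $\lambda_j=\lambda_j^*+\lambda_j^0u_j$, where $u$ belongs to the Euclidean space $E=\{u:\sum\lambda^0_ju_j=0\}$. Write also
$$G_j(x^*+h)=\mu^*+2\langle a_j,h\rangle+h^TQ_jh .$$
For the analysis, change the coordinates of $h$ linearly so that $\sum\lambda_j^*Q_j=\mathrm{Id}$. The new norm is at least $\beta$ times the old one. Set
$$a(u)=\sum\lambda_j^0u_ja_j,\qquad Q(u)=\sum\lambda_j^0u_jQ_j .$$
Since the $Q_j$ are positive definite, $\|Q(u)\|\le2|u|$. For $|u|\le1/4$, we have
$$h(u):=x(\lambda)-x^*=-(\mathrm{Id}+Q(u))^{-1}a(u),$$
$$F(u):=\mu^*-D(\lambda)=a(u)^T(\mathrm{Id}+Q(u))^{-1}a(u).$$
Thus $|h(u)|\le2|a(u)|$ and $\frac12|a(u)|^2\le F(u)\le2|a(u)|^2$. It suffices to reach $|a(u)|\le\beta^3/2$.

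Completing the square around $h(u)$ gives
$$F(u+v)=F(u)+F'(u)v+J^T(\mathrm{Id}+Q(u+v))^{-1}J,\qquad J=a(v)+Q(v)h(u).$$
The second-order Taylor polynomial $T(v)$ of $F$ at $u$ is obtained by replacing $Q(u+v)$ with $Q(u)$. It is convex. For $|u|,|u+v|\le1/4$, it satisfies
$$|F(u+v)-T(v)|\le C\,|v|\,\big(|a(u)|^2+|a(u+v)|^2\big). \tag{9}$$
From now on, $C$ denotes absolute constants. Let $\sigma_1\ge\sigma_2\ge\dots$ be the singular values of the linear map $a$ on $E$, completed by zeros.

**One step.** Suppose that $|u|\le\eta$ and $0<|a(u)|\le\sigma_ir$, where $\eta$ and $r$ are smaller than an absolute constant. Choose a power of two $\rho$ such that $\rho r^2$ lies between $\sigma_i^2r^3+\sigma_{i+1}^2\eta^2$ and twice this number. Let $v\in E$ minimize
$$\Phi(v)=T(v)+\rho|v|^2 .$$
Computing $v$ from $\lambda$, $\lambda^0$ and $\rho$ amounts to solving a linear system. We claim that
$$|v|\le Cr,\qquad|a(u+v)|\le C(\sigma_ir^{3/2}+\sigma_{i+1}\eta). \tag{10}$$

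Let $-v_0$ be the projection of $u$ onto the first $i$ singular directions. Then $|v_0|\le r$ and $|a(u+v_0)|\le\sigma_{i+1}\eta$. By (9), $\Phi(v_0)\le C\rho r^2$.

On the other hand, $|a(u)|^2\le\sigma_i^2r^2\le\rho r$. So (9) gives, for all $v'$ of norm smaller than an absolute constant,
$$\Phi(v')\ge\tfrac14|a(u+v')|^2+\rho|v'|^2-C\rho r|v'| .$$
Thus $\Phi>\Phi(v_0)$ on the sphere $|v'|=C'r$, for a large constant $C'$. By convexity, $|v|\le C'r$. The same lower bound then gives $|a(u+v)|^2\le C\rho r^2$. This proves (10).

**One phase.** Phase $i$ starts from a point with $|u|\le\eta_i$ and $|a(u)|\le\sigma_i\eta_i$. Let $C\geq1$ be the constant of (10), and set
$$\eta=(1+2C)\eta_i,\qquad r_0=\eta_i,\qquad r_{k+1}=r_k^{5/4}.$$
Perform steps with $r=r_0,r_1,\dots$ in turn. If $\eta_i$ is small, the total displacement is at most $2C\eta_i$, so that $|u|\le\eta$ throughout. After the step with $r_k$, we have
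$$|a(u)|\le\tfrac12\sigma_ir_{k+1}+C\sigma_{i+1}\eta .$$
If the second term is at most the first, we go on with $r_{k+1}$. Otherwise $|a(u)|\le2C\sigma_{i+1}\eta$, and we start phase $i+1$ with $\eta_{i+1}=2C\eta$.

**The whole program.** Start phase $1$ at $\lambda^0$, and stop as soon as $|a(u)|\le\beta^3/2$. There are at most $|I|$ phases. The numbers $\eta_i$ grow geometrically, so the initial accuracy keeps all of them small.

The number $\sigma_1$ is bounded by a moderate number. Before we stop, $\sigma_ir\ge|a(u)|>\beta^3/2$. It follows that every $r$ and every $\rho$ used is moderate. As $r_k$ decreases doubly exponentially, each phase has polynomially many steps. Finally, output $x(\lambda)$. ∎

The program depends on the instance through $I$, $\lambda^0$ and the numbers $\rho$. Only its existence is needed.

## 3.4. End of the proof of Theorem 1.2

The algorithm guesses a system (8) and a program of polynomial length computing a point $x$. It represents every value as a quotient of two integers given by division-free programs. With the PosSLP oracle, it checks that no division by zero occurs and that $g_j(x)\ge-\beta$ for all $j$.

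If it accepts, the instance is feasible by Fact 3.2. Conversely, if the instance is feasible, take the point $x$ of Proposition 3.3. Since $g_j(x^*)\ge-\beta^2|x^*|^2\ge-\beta/2$, the point $x^*$ is at distance at least $1/2$ from the boundary of $\mathcal B$. So $x\in\mathcal B$, and
$$g_j(x)\ge g_j(x^*)-\beta/2\ge-\beta .$$
Hence some guess is accepted. ∎
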